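\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{claimproof}{\noindent\emph{Proof of Claim.} }{\hfill$\triangleleft$\smallskip}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\pot}{\mathrm{potato}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Quasipolynomial-time algorithm for Maximum Weight Independent Set in graphs with no long induced thetas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{theta} consists of three internally disjoint paths of length at least two with the same ends. The \textsc{Max Weight Independent Set} problem (MWIS) is known to be solvable in quasipolynomial time in graphs with no long induced claw, in graphs with no long hole, and in graphs with no even hole. Each of these results has its own proof, but the three classes share a property: their members contain no induced theta whose three paths are all long.

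We show that this property alone suffices. For every fixed $t$, MWIS can be solved exactly in quasipolynomial time in graphs with no induced theta whose paths all have length at least $t$. No bound on the degree, the clique number or the size of bicliques is needed. In particular, MWIS is solvable in quasipolynomial time in graphs excluding any fixed theta as an induced minor, where an approximation scheme and a subexponential-time algorithm were known.
\end{abstract}

\section{Introduction}

In the \textsc{Max Weight Independent Set} problem (MWIS) we are given a graph with nonnegative integer weights on its vertices, and we look for a heaviest set of pairwise nonadjacent vertices. The problem is \textsf{NP}-hard, and a long line of research asks which induced subgraphs have to be forbidden to make it tractable. A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$.

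If a single connected graph $H$ is forbidden, then by a result of Alekseev~\cite{Alekseev} the problem stays hard unless $H$ is a path or a subdivided claw. Every such $H$ is an induced subgraph of some \emph{long claw} $S_{t,t,t}$, the tree made of three paths of length $t$ with a common end. Abrishami, Chudnovsky, Dibek, and Rz\k{a}\.zewski~\cite{ACDR} solved MWIS in polynomial time in $S_{t,t,t}$-free graphs of bounded degree. The degree bound was later relaxed to the exclusion of a biclique, first as a subgraph~\cite{ACDPR} and then as an induced subgraph~\cite{CR}. Without further assumptions, quasipolynomial-time algorithms were found by Gartland and Lokshtanov~\cite{GL} for excluded paths, and by Gartland, Lokshtanov, Masa\v{r}\'ik, Pilipczuk, Pilipczuk, and Rz\k{a}\.zewski~\cite{GLMPPR} for excluded long claws.

Other tractable classes arise from forbidding infinitely many graphs. A \emph{hole} is an induced cycle of length at least four. MWIS is solvable in quasipolynomial time in graphs with no long hole~\cite{GLPPR} and in graphs with no even hole~\cite{CGHLS}; for the latter, Hoang~\cite{Hoang} recently gave a polynomial-time algorithm in the unweighted case. These classes contain arbitrarily long claws, so it is natural to look for a common reason for tractability.

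A \emph{theta} is a graph consisting of two nonadjacent vertices and three internally disjoint paths between them, with no other edges. It is \emph{$t$-long} if each of the three paths has length at least $t$. Every $(t+1)$-long theta contains $S_{t,t,t}$. Every $t$-long theta contains an even hole of length at least $2t$, since two of its paths have the same parity. Hence each class above excludes all $t$-long thetas, for some $t$.

Much less has been published on excluding thetas alone. Even for graphs with no induced theta at all, the complexity of the problem is listed as open in~\cite{MT}; a quasipolynomial-time algorithm is known when pyramids and generalized prisms are excluded too~\cite{CHLS}. For long thetas, the closest work is that of Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, Reinald, and Rz\k{a}\.zewski~\cite{CMPRR}. They exclude a long theta, or a disjoint union of long thetas, as an \emph{induced minor}, and obtain a quasipolynomial-time approximation scheme and an exact algorithm running in time $2^{\Oh(\sqrt{n\log n})}$. Excluding a theta as an induced minor is far more restrictive than excluding its induced subdivisions. For example, no line graph contains an induced theta, while line graphs of large walls contain any given theta as an induced minor.

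The main result of this paper is the following.

\begin{theorem}\label{thm:algorithm}
There is an absolute constant $C$ such that, for every fixed $t\geq 2$, MWIS can be solved in time $n^{\Oh(\log^C n)}$ in $n$-vertex graphs with no induced $t$-long theta.
\end{theorem}

The algorithm is deterministic. As usual, the dependence on the bit length of the weights is polynomial and is suppressed. By the remarks above, and because a subdivision of a graph contains that graph as an induced minor, we obtain the following.

\begin{corollary}\label{cor:classes}
For every fixed theta $\Theta$ and integer $t$, MWIS can be solved in quasipolynomial time in:
\begin{enumerate}[(a)]
\itemsep0em
\item graphs with no induced subdivision of $\Theta$;
\item graphs that exclude $\Theta$ as an induced minor;
\item graphs with no even hole of length at least $t$;
\item $S_{t,t,t}$-free graphs.
\end{enumerate}
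\end{corollary}

Item (d) is the theorem of~\cite{GLMPPR}, which our proof does not use; we do not improve its running time. Bonnet and Chang~\cite{BC} showed that the problem is \textsf{NP}-hard in graphs excluding the $5\times5$ grid as an induced minor, and asked which planar graphs give quasipolynomial-time algorithms. Item (b) answers this for all thetas.

The result of~\cite{BC} also shows that $\Theta$ cannot be replaced by a large wall in item (a), unless all problems in \textsf{NP} are solvable in quasipolynomial time. Nor can three paths be replaced by four, as subcubic graphs contain no such configuration and MWIS is \textsf{NP}-hard in subcubic graphs.

\subsection{Outline of the proof}

We work with \emph{reductions}, defined in Section~\ref{sec:reductions}. Informally, a reduction replaces an instance by quasipolynomially many smaller ones, using branching and the matching-based treatment of extended strip decompositions from~\cite{CPPT}. Theorem~\ref{thm:algorithm} follows by applying the next result a logarithmic number of times.

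\begin{theorem}\label{thm:combinatorial}
Let $t\geq2$ be fixed and let $G$ be a graph with no induced $t$-long theta. Every set $U\subseteq V(G)$ can be reduced to subsets of size at most $|U|/2$.
\end{theorem}

\paragraph{Step 1. Obtaining dominated separators.}
We first reduce to instances with a balanced separator that consists of the neighborhoods of $\Oh(\log^2n)$ vertices. If there is no such separator, then after branching we find several balanced extended strip decompositions, each missing a different part of the graph. Each of them is used to cut off what the others miss, which leads to a decomposition of the whole instance. This is done in Section~\ref{sec:separators}.

\paragraph{Step 2. Making balls small.}
Given a set $W$, we use these separators to reduce to instances in which every ball of polylogarithmic radius contains only a small fraction of $W$. See Section~\ref{sec:spreading}.

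\paragraph{Step 3. Separating distant vertices.}
If two vertices are at large polylogarithmic distance, we reduce to instances in which they lie in different components. The idea is that many paths running between them cannot be linked by subdivided claws at both ends, so one of the two sides has an extended strip decomposition. See Section~\ref{sec:cutting}.

\paragraph{Step 4. Intersecting the balls.}
We construct $\Oh(\log n)$ dominated separators one after another. By Step~2, we can arrange that no vertex is close to all of them. By Step~3, we can disconnect their parts that are far from each other. A large component would meet all the separators, so it would contain a vertex close to all of them. See Section~\ref{sec:main}.

\medskip
Several ingredients come from earlier work. Branching on vertices whose neighborhoods hit many objects is due to Gartland and Lokshtanov~\cite{GL}, who also introduced the idea of accumulating many separators. We use the version with buckets from~\cite{PPR}. Step~1 is modeled on the alternative between dominated separators and extended strip decompositions proved for $S_{t,t,t}$-free graphs in~\cite{GLMPPR}. Applying the three-in-a-tree theorem to parts of a Gy\'arf\'as path, and counting the anticomplete paths that can touch a particle, follows~\cite{MMMOPRS,BMNP}. A related way of combining two decompositions appears in~\cite{CR}.

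\section{Background and definitions}

From now on $t\geq2$ is fixed, and $G$ is a graph on $n\geq2$ vertices with no induced $t$-long theta. Constants hidden in the $\Oh(\cdot)$ notation may depend on $t$. A quantity is \emph{polylogarithmic} if it is $\Oh(\log^c n)$ for an absolute constant $c$, and \emph{quasipolynomial} if it is $n^{\Oh(\log^c n)}$.

We identify subsets of $V(G)$ with the subgraphs they induce. By $N[X]$ we denote the closed neighborhood of $X$ in $G$, and for a set $F$ we put $N_F[X]=N[X]\cap F$ and $N_F(X)=N_F[X]\setminus X$. Distance in $F$ is denoted by $\dist_F$, and $N^r_F[X]$ is the set of vertices at distance at most $r$ from $X$ in $F$. A set $X$ \emph{touches} $Y$ if it meets $N[Y]$; otherwise $X$ and $Y$ are \emph{anticomplete}. A set $\Omega$ \emph{separates} $s$ from $s'$ in $F$ if it meets every path from $s$ to $s'$ in $F$. A \emph{mass function} is a probability distribution $\mu$ on $V(G)$.

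We use the Gy\'arf\'as path argument~\cite{Gyarfas} in the following standard form.

\begin{lemma}\label{lem:gyarfas}
For every mass function and every nonempty connected set $D$, there is an induced path $P$ in $D$ such that each component of $D\setminus N[P]$ has mass at most $1/2$.
\end{lemma}
\begin{proof}
Let $D_0=D$ and choose any $p_1\in D$. As long as $D_{i-1}\setminus N[p_i]$ has a component $D_i$ of mass greater than $1/2$, choose a neighbor $p_{i+1}\in D_{i-1}$ of $p_i$ that has a neighbor in $D_i$. It exists because $D_{i-1}$ is connected and meets $N[p_i]$. The chosen vertices form the required path.
\end{proof}

\subsection{Extended strip decompositions}

An \emph{extended strip decomposition} $(H,\eta)$ of a set $F$ consists of a simple graph $H$ and a partition of $F$ into possibly empty sets: a \emph{strip} $\eta(e)$ for each edge $e$ of $H$, an \emph{atom} $\eta(x)$ for each vertex $x$ of $H$, and an atom $\eta(xyz)$ for each triangle $xyz$ of $H$. For each end $x$ of an edge $e$ there is also a set $\eta(e,x)\subseteq\eta(e)$, called a \emph{segment} at $x$. The union of the segments at $x$ is $\pot(x)$. The following conditions must hold.
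\begin{itemize}
\itemsep0em
\item For distinct edges $e,f$, vertices $u\in\eta(e)$ and $v\in\eta(f)$ are adjacent if and only if $e$ and $f$ have a common end $x$ with $u\in\eta(e,x)$ and $v\in\eta(f,x)$.
\item $N_F(\eta(x))\subseteq\pot(x)$ for every vertex $x$ of $H$.
\item Every vertex of $N_F(\eta(xyz))$ lies in $\eta(e,p)\cap\eta(e,q)$ for some edge $e=pq$ of the triangle $xyz$.
\end{itemize}
For $Z\subseteq F$, we call $(H,\eta)$ a decomposition of $(F,Z)$ if for each $z\in Z$ there is a vertex $x$ of degree one in $H$ with $\pot(x)=\{z\}$. The vertices of $Z$ are \emph{terminals}. Each strip contains at most two terminals. We say that $Z$ is \emph{constricted} in $F$ if no induced tree in $F$ contains three vertices of $Z$.

\begin{theorem}[Chudnovsky, Seymour~\cite{CS}]\label{thm:tree}
Given $Z\subseteq F$ with $|Z|\geq2$, in polynomial time we can find either an induced tree in $F$ containing three vertices of $Z$, or an extended strip decomposition of $(F,Z)$.
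\end{theorem}

If $F$ is disconnected, we apply the theorem to each component. A component with no terminal becomes an atom. A component with one terminal $z$ is represented by an edge $xy$ whose strip and segments equal $\{z\}$, with the remaining vertices in $\eta(y)$.

A decomposition has polynomially many \emph{particles}: the atoms and, for each edge $xy$, four specified subsets of $\eta(xy)\cup\eta(x)\cup\eta(y)\cup\bigcup_z\eta(xyz)$. All we need is that each particle meets at most one strip, and the following result.

\begin{theorem}[Chudnovsky, Pilipczuk, Pilipczuk, Thomass\'e~\cite{CPPT}]\label{thm:matching}
Given an extended strip decomposition $(H,\eta)$ of $F$ and a maximum-weight independent set of each particle, we can find a maximum-weight independent set of $F$ in time polynomial in $|F|+|V(H)|$.
\end{theorem}

It is more convenient for us to work with \emph{pieces}. For an edge $e$ of $H$, the piece $\Pi_e$ is the union of $\eta(e)$ and all atoms that have a neighbor in $\eta(e)$. An atom with no neighbor in the rest of $F$ is also a piece. Every vertex of $F$ lies in a piece. Intersecting all sets of a decomposition with $F'\subseteq F$ gives a decomposition of $F'$, and each of its pieces is contained in an old piece. A set \emph{crosses} $x\in V(H)$ if it meets two different segments at $x$.

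\begin{lemma}\label{lem:pieces}
Let $e=xy$ be an edge of $H$ and let $C\subseteq F$ be connected.
\begin{enumerate}[(i)]
\itemsep0em
\item If $C$ meets at most one strip, then $C$ is contained in a piece. If that strip is $\eta(e)$, then $C\subseteq\Pi_e$.
\item $N_F(\Pi_e)\subseteq\pot(x)\cup\pot(y)$.
\item If $C$ meets $\eta(e)$ and another strip, then $C$ crosses $x$ or $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (i) holds because atoms are pairwise anticomplete. For (ii), every atom attached to $\eta(e)$ is $\eta(x)$, $\eta(y)$ or some $\eta(xyz)$, and all neighbors of these atoms lie in $\pot(x)\cup\pot(y)$. So do all neighbors of $\eta(e)$ in other strips.

For (iii), take a shortest path in $C$ from $\eta(e)$ to another strip, say $\eta(f)$. Its interior is empty or lies in one atom. In every case the definition shows that $e$ and $f$ have a common end $p$ such that the ends of the path lie in $\eta(e,p)$ and $\eta(f,p)$.
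\end{proof}

\begin{lemma}\label{lem:terminals}
Let $(H,\eta)$ be a decomposition of $(F,Z)$. Let $P_1,\ldots,P_k\subseteq F$ be pairwise anticomplete connected sets, where $P_j$ contains a terminal $z_j$.
\begin{enumerate}[(i)]
\itemsep0em
\item Each potato meets at most one of the sets $P_j$.
\item For each piece $\Pi$, the set $N_F[\Pi]$ meets at most two of the sets $P_j$.
\item If $C_1,\ldots,C_k\subseteq F$ are pairwise anticomplete connected sets with $C_j\cap P_j\neq\emptyset$ for all $j$, then each potato meets at most six of the sets $C_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Different segments at $x$ are complete to each other. Hence, if two anticomplete sets meet $\pot(x)$, they meet it in one and the same segment.

(i) Suppose $P_1$ and $P_2$ meet $\pot(x)$, in the segment $\eta(e,x)$ with $e=xy$. This segment has at least two vertices, so any terminal in $\eta(e)$ is the unique vertex of $\pot(y)$. Neither set crosses $x$. By Lemma~\ref{lem:pieces}(iii), each of them crosses $y$ or has its terminal in $\eta(e)$. Thus both meet $\pot(y)$. Then neither crosses $y$, and $z_1=z_2$, a contradiction.

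(ii) A piece that is a single atom with no neighbors meets no $P_j$. So let $\Pi=\Pi_{xy}$, and suppose $P_j$ meets $N_F[\Pi]$. Either $z_j\in\eta(xy)$, or $z_j\notin\Pi$ and $P_j$ meets $N_F(\Pi)$. In both cases $P_j$ meets $\pot(x)\cup\pot(y)$, and (i) applies.

(iii) We may assume that the sets $C_j$ meeting $\pot(x)$ all meet one segment $\eta(e,x)$. For each such $j$, either $z_j\in\eta(e)$, or $C_j\cup P_j$ crosses an end $p$ of $e$. The former happens for at most two indices. In the latter case $P_j$ meets $\pot(p)$ or $C_j$ crosses $p$. For a given $p$, each of these happens for at most one index.
\end{proof}

A vertex $x$ of $H$ is \emph{resolved} in $F'\subseteq F$ if $F'$ does not cross $x$. We will use three rules that delete vertices from $F'$ to resolve an unresolved vertex $x$.
\begin{description}
\itemsep0em
\item[Selection:] choose one segment at $x$ and delete all the others. Every independent set survives for some choice.
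\item[Domination:] choose two vertices of $F'$ in different segments at $x$ and delete their closed neighborhoods. This deletes all of $\pot(x)$.
\item[Discarding:] if $F'$ is a union of given pairwise anticomplete sets, then one of these sets contains $F'\cap\pot(x)$; delete that set.
\end{description}

\begin{lemma}\label{lem:isolation}
Let $\Pi$ be a piece and let $F'\subseteq F$. By at most four applications of any one of these rules we obtain a set $F''\subseteq F'$ and three pieces, not necessarily distinct, such that every connected subset of $F''$ meeting $N_F[\Pi]$ is contained in one of the three pieces.
\end{lemma}
\begin{proof}
If $\Pi$ is an atom with no neighbors, there is nothing to do. Let $\Pi=\Pi_e$ with $e=xy$. First resolve $x$ and $y$. Let $e_x$ be the edge whose segment at $x$ still meets the current set, with $e_x=e$ if there is none, and define $e_y$ similarly. Now resolve the other ends of $e_x$ and $e_y$, and call the result $F''$.

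Let $C\subseteq F''$ be connected and meet $N_F[\Pi]$. If $C$ meets the strip of $e$, $e_x$ or $e_y$, then it lies in the corresponding piece by Lemma~\ref{lem:pieces}(iii) and (i). Otherwise $C$ avoids $\pot(x)\cup\pot(y)$, so $C\subseteq\Pi$ by Lemma~\ref{lem:pieces}(ii).
\end{proof}

We refer to this procedure as \emph{isolating} $\Pi$.

\subsection{Reductions}\label{sec:reductions}

A \emph{step} replaces a set $U\subseteq V(G)$ by $n^{\Oh(1)}$ sets, called its \emph{children}, in one of three ways.
\begin{description}
\itemsep0em
\item[Branching] on distinct $v_1,\ldots,v_k\in U$. The children are $U\setminus(\{v_1,\ldots,v_{i-1}\}\cup N[v_i])$ for $i=1,\ldots,k$, and $U\setminus\{v_1,\ldots,v_k\}$.
\item[Covering.] The children are any sets such that every independent subset of $U$ is contained in one of them.
\item[Decomposing.] The children are the sets $\Pi\cap U$, where $\Pi$ ranges over the pieces of a given extended strip decomposition, of polynomial size, of a superset of $U$.
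\end{description}
Splitting $U$ into components is a decomposing step. Isolating a piece by selection, in all possible ways, is a covering step. So is replacing $U$ by a superset; we will use this to \emph{put back} deleted vertices.

\begin{lemma}\label{lem:step}
Given a step applied to $U$ and any $A\subseteq U$, we can solve MWIS in $A$ in polynomial time, using $n^{\Oh(1)}$ calls to MWIS on subsets of the children.
\end{lemma}
\begin{proof}
For branching, we distinguish cases according to the first $v_i$ in the solution, if any. For covering, we take the best solution over the intersections of $A$ with the children. For decomposing, we restrict the decomposition to $A$ and use Theorem~\ref{thm:matching}. By Lemma~\ref{lem:pieces}(i), every component of a particle is contained in a child.
\end{proof}

A \emph{reduction} of $U$ is a rooted tree of steps with root $U$, and its leaves are the \emph{outcomes}. We say that $U$ \emph{can be reduced} to sets with some property if we can compute, in quasipolynomial time, a reduction of polylogarithmic depth all of whose outcomes have this property. We may compose polylogarithmically many such reductions; when doing so, we describe one root-to-leaf path. Intersecting a reduction of $U$ with $A\subseteq U$ gives a reduction of $A$, after dropping the branches for vertices outside $A$. Note that reductions do not depend on the weights.

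A \emph{bucket system} is a probability distribution on polynomially many \emph{buckets}, each of which is a quasipolynomial-size family of nonempty vertex sets. For a bucket $B$, let $B[U]$ consist of the members of $B$ contained in $U$. Choose a random bucket $B$ and, if $B[U]\neq\emptyset$, a uniformly random member of $B[U]$. A vertex $v\in U$ is \emph{$\eps$-heavy} in $U$ if, with probability at least $\eps$, a member is chosen and it touches $v$.

\begin{lemma}[cf.~\cite{GL,PPR}]\label{lem:branching}
Suppose we are given one or two bucket systems, and $1/\eps$ is polylogarithmic. Every set $U$ can be reduced to subsets that have no $\eps$-heavy vertex for the given systems.
\end{lemma}
\begin{proof}
Let $\Phi(U)$ be the sum, over the systems, of the expected value of $\ln(1+|B[U]|)$. It is polylogarithmic and does not increase when vertices are deleted. Removing a fraction $f$ of a nonempty bucket of size $b$ decreases $\ln(1+b)$ by at least $fb/(1+b)\geq f/2$. So deleting the closed neighborhood of an $\eps$-heavy vertex decreases $\Phi$ by at least $\eps/2$.

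Choose $v_1,v_2,\ldots$ for as long as possible so that $v_i$ is $\eps$-heavy in $U\setminus\{v_1,\ldots,v_{i-1}\}$, and branch on this sequence. The last child is an outcome, and we recurse on the others. The depth is at most $1+2\Phi(U)/\eps$.
\end{proof}

\section{Dominated separators}\label{sec:separators}

Put $d=\lceil c\log^2n\rceil$, where $c$ is a sufficiently large constant depending on $t$. A \emph{$\mu$-splitter} of $U$ is a set $S\subseteq U$ with $|S|\leq d$ such that every component of $U\setminus N[S]$ has mass at most $1/2$. If $\mu(U)\leq1/2$, then the empty set is a $\mu$-splitter. A $\mu$-splitter, if one exists, can be found in quasipolynomial time by exhaustive search.

\subsection{Reducing to instances with a splitter}

\begin{theorem}\label{thm:splitter}
Suppose we are given a mass function $\mu$ and a bucket system, and $1/\eps$ is polylogarithmic. Every set $U$ can be reduced to subsets $U'$ such that either $\mu(U')\leq1/2$, or $U'$ has a $\mu$-splitter and no $\eps$-heavy vertex. In particular, every outcome has a $\mu$-splitter.
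\end{theorem}
\begin{proof}
Call an extended strip decomposition \emph{balanced} if all its pieces have mass at most $1/2$. This property is preserved by restriction.

Let $K\subseteq U$ induce $S_{t,t,t}$. Let $K^\circ$ be $K$ without its leaves, so $|K^\circ|=3t-2$, and let $F_K$ consist of $U\setminus N[K^\circ]$ and the three leaves. The leaves are constricted in $F_K$, because a minimal induced tree containing them would form a $t$-long theta together with $K$. Using Theorem~\ref{thm:tree}, we fix a decomposition of $F_K$ with the leaves as terminals. Call $K$ \emph{central} if this decomposition is balanced.

Apply Lemma~\ref{lem:branching}, with threshold $\min(\eps,1/4)$, to the given system and to the system whose only bucket consists of the central claws. Let $X$ be an outcome. If $X$ has a $\mu$-splitter, we are done with it. So assume that for every $J\subseteq X$ with $|J|\leq d$, the graph $X\setminus N[J]$ has a component $D(J)$ of mass greater than $1/2$. Note that $D(J')\subseteq D(J)$ whenever $J\subseteq J'$. We will reduce $X$ to subsets of mass at most $1/2$.

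Isolating a piece by domination, starting with $F\cap X$, gives the following fact.
\begin{quote}
$(*)$ Let $\Pi$ be a piece of a decomposition of a set $F$, and suppose $D(J)\subseteq F$ with $|J|\leq d-8$. There is $Q\subseteq X$ with $|Q|\leq8$ such that $D(J\cup Q)$ is disjoint from $N_F[\Pi]$ or contained in a piece. If the decomposition is balanced, the first alternative holds.
\end{quote}

For $R\subseteq X$, let $\ord(R)$ be the least size of a set $J\subseteq X$ such that $R$ is anticomplete to $D(J)$; we say that such a set $J$ \emph{hides} $R$. If there is none of size at most $d$, put $\ord(R)=d+1$. The function $\ord$ is monotone and subadditive, and a single vertex has order at most one. It can be evaluated in quasipolynomial time.

\begin{claim}\label{clm:balanced}
Consider a decomposition of $(F,Z)$, where $D(J)\subseteq F$ and $|J|\leq d-8$. If $F\cap X$ contains three pairwise anticomplete connected sets, each containing a terminal and having order greater than $|J|+8$, then the decomposition is balanced.
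\end{claim}
\begin{claimproof}
Suppose a piece $\Pi$ has mass greater than $1/2$, and take $Q$ from $(*)$. The set $D(J\cup Q)$ meets $\Pi$, so it is contained in a piece $\Pi'$. Each of the three sets touches $D(J\cup Q)$ and hence meets $N_F[\Pi']$. This contradicts Lemma~\ref{lem:terminals}(ii).
\end{claimproof}

A \emph{$k$-leg} is an induced path in $X$, split into an initial part $A$ and the remaining part $B$, such that $\ord(A)=k$ and $\ord(B)=3k+9$.

\begin{claim}\label{clm:legs}
Let $k=\Oh(1)$. For every $Q\subseteq X$ with $|Q|\leq d/2$, we can find $27$ pairwise anticomplete $k$-legs in $D(Q)$.
\end{claim}
\begin{claimproof}
Let $P$ be the path given by Lemma~\ref{lem:gyarfas} for $D(Q)$. If a set $J$ with $|J|\leq d/2$ hid $P$, then $D(J\cup Q)$ would be a connected subset of $D(Q)\setminus N[P]$ of mass greater than $1/2$. Hence $\ord(P)>d/2$.

We cut the required parts off $P$ one by one, skipping one vertex between consecutive legs. Adding a vertex increases the order by at most one, so each prescribed order is attained exactly. By subadditivity the remainder always has order at least $d/2-\Oh(1)$, so the process does not get stuck.
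\end{claimproof}

Put $a=4t+6$.

\begin{claim}\label{clm:noclaw}
Suppose $X$ contains no central claw. Let $(A_i,B_i)$, for $i=1,2,3$, be pairwise anticomplete $k$-legs, where $a\leq k=\Oh(1)$. Then $X\setminus N[A_1\cup A_2\cup A_3]$ has a balanced decomposition and contains $D(J)$ for some $J$ with $|J|\leq3k$.
\end{claim}
\begin{claimproof}
Let $J$ be the union of smallest sets hiding $A_1$, $A_2$ and $A_3$. Let $z_i$ be the last vertex of $A_i$, and put
\[
F=\bigl(X\setminus N[A_1\cup A_2\cup A_3]\bigr)\cup\{z_1,z_2,z_3\}\cup B_1\cup B_2\cup B_3.
\]
Each $z_i$ has degree one in $F$.

Suppose an induced tree in $F$ contains $z_1,z_2,z_3$. A minimal such tree is a subdivided claw with these leaves. Adding $A_1,A_2,A_3$ gives an induced subdivided claw $T$, each of whose three paths has length at least $k$. Let $K\subseteq T$ be the copy of $S_{t,t,t}$ with the same center. The three components of $T\setminus K^\circ$ lie in $F_K\cap X$, and each contains a leaf of $K$. Each also contains all but at most $t-1$ vertices of some $A_i$, so its order is at least $k-t+1>|K^\circ|+8$. As $D(K^\circ)\subseteq F_K$, Claim~\ref{clm:balanced} shows that $K$ is central, a contradiction.

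Thus Theorem~\ref{thm:tree} gives a decomposition of $(F,\{z_1,z_2,z_3\})$. It is balanced by Claim~\ref{clm:balanced}, applied to $J$ and the sets $\{z_i\}\cup B_i$. It remains to restrict it.
\end{claimproof}

\begin{claim}\label{clm:cover}
We can find sets $F_1,\ldots,F_m\subseteq X$ with balanced decompositions, where $m=\Oh(\log n)$, and sets $J_1,\ldots,J_m\subseteq X$ of size $\Oh(1)$, such that $D(J_j)\subseteq F_j$ for every $j$, and any two vertices of $X$, equal or not, lie in a common set $F_j$.
\end{claim}
\begin{claimproof}
Suppose first that $X$ contains central claws. Each vertex of $X$ touches fewer than a quarter of them. So any two vertices lie in $X\setminus N[K^\circ]$ for more than half of the central claws $K\subseteq X$. Choosing claws greedily, we cover all pairs with $\Oh(\log n)$ sets $F_j=X\setminus N[K^\circ]$, and we take $J_j=K^\circ$.

Now suppose $X$ contains no central claw. Put $b=3a+9$, and take $27$ pairwise anticomplete $b$-legs with initial parts $A_1,\ldots,A_{27}$. Group them into nine triples and apply Claim~\ref{clm:noclaw} to each triple, obtaining $F_1,\ldots,F_9$ and $J_1,\ldots,J_9$. It suffices to prove that every $u\in X$ touches at most four of the sets $A_i$, since then two vertices together rule out at most eight of the sets $F_j$.

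Let $Q_0$ consist of $u$ and of smallest sets hiding $A_1,\ldots,A_{27}$. Take three pairwise anticomplete $a$-legs in $D(Q_0)$. Claim~\ref{clm:noclaw} gives a set $F$ with a balanced decomposition and a set $J$ with $|J|\leq3a$ and $D(J)\subseteq F$. The new legs are anticomplete to $u$ and to all $A_i$, so $F$ contains $u$ and all $A_i$.

Suppose five of the sets $A_i$ touch $u$. Starting with their union, isolate a piece containing $u$ by discarding. At least one set $A_i$ survives, and by Lemma~\ref{lem:isolation} it lies in a piece $\Pi$. By $(*)$ there is $Q$ with $|Q|\leq8$ such that $D(J\cup Q)$ is disjoint from $N_F[\Pi]$. As $D(J\cup Q)\subseteq F$, the set $J\cup Q$ hides $A_i$. Thus $\ord(A_i)\leq3a+8<b$, a contradiction.
\end{claimproof}

Let $J=J_1\cup\dots\cup J_m$. For each $j$ and each $s\in J\cap F_j$, we isolate by selection a piece containing $s$ in the decomposition of $F_j$. This takes $\Oh(m^2)$ covering steps. Let $X'\subseteq X$ be an outcome, and let $Y_{j,s}$ be the union of the components of $X'\cap F_j$ that meet $N[s]$. By Lemma~\ref{lem:isolation}, $Y_{j,s}$ is contained in the union of three pieces of the decomposition of $F_j$. Put
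\[
Y=\Bigl(X'\setminus\bigcap_{j}D(J_j)\Bigr)\cup\bigcup_{j,s}Y_{j,s}.
\]

We show that $Y$ is anticomplete to $X'\setminus Y$. Suppose $u\in Y$ is adjacent to $v\in X'\setminus Y$. Then $v\in D(J_j)\subseteq F_j$ for all $j$, so $u$ belongs to no set $Y_{j,s}$. Hence $u\notin D(J_i)$ for some $i$. Since $v\in D(J_i)$, we have $u\in N[s]$ for some $s\in J_i$. Choose $j$ with $s,u\in F_j$. Then $u\in Y_{j,s}$, a contradiction.

Next, apply $(*)$ to each of the $\Oh(m^2)$ pieces that cover the sets $Y_{j,s}$, and let $S$ be the union of $J$ and the resulting sets $Q$. By the choice of $d$ we have $|S|\leq d$. The set $D(S)$ is disjoint from $Y$, so $\mu(Y)<1/2$.

Finally, $X'\setminus Y\subseteq F_1$. Restrict the decomposition of $F_1$ to $X'\setminus Y$, and add $Y$ as the atom of a new isolated vertex. This is a balanced decomposition of $X'$, and one decomposing step finishes the proof.
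\end{proof}

\subsection{Making balls small}\label{sec:spreading}

\begin{lemma}\label{lem:spreading}
Let $W\subseteq V(G)$, and let $r$ and $1/\delta$ be polylogarithmic. Every set $U$ can be reduced to subsets $U'$ such that $|W\cap N^r_{U'}[v]|\leq\delta|W|$ for all $v\in U'$.
\end{lemma}
\begin{proof}
An ordered pair of vertices of $W$, possibly equal, is \emph{close} if both lie in the current set and are at distance at most $2r$ in it. Suppose some ball of radius $r$ contains a set $W'\subseteq W$ with $|W'|>\delta|W|$. All pairs from $W'$ are then close.

Let $\mu$ be uniform on $W'$. For each ordered pair from $W'$, create a bucket consisting of all paths of length at most $2r$ between its vertices, and give all buckets the same probability. Apply Theorem~\ref{thm:splitter} with $\eps=1/(4d)$.

We claim that in every outcome $U'$, at most $3/4$ of the pairs from $W'$ are close. This is clear if $\mu(U')\leq1/2$. Otherwise $U'$ has a $\mu$-splitter $S$ and no $\eps$-heavy vertex. At most half of the pairs lie within one component of $U'\setminus N[S]$. So if the claim fails, then for more than a quarter of the buckets $B$, the family $B[U']$ is nonempty and all its members touch $S$. Then some vertex of $S$ is $\eps$-heavy, a contradiction.

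Thus the number of close pairs drops by at least $\delta^2|W|^2/4$. After at most $4/\delta^2$ repetitions we are done.
\end{proof}

\section{Separating distant vertices}\label{sec:cutting}

This section is devoted to the following result.

\begin{theorem}\label{thm:cut}
There is a polylogarithmic $\lambda$ with the following property. If $s,s'\in U$ and $\dist_U(s,s')>\lambda$, then $U$ can be reduced to subsets that contain $s$ and $s'$ in different components.
\end{theorem}

\subsection{Destroying bridges}

Let $L,R\subseteq U$ satisfy $\dist_U(L,R)\geq t+2$, and let $s\in L$ and $s'\in R$. A \emph{bridge} is an induced path in $U$ from a vertex $y\in L$ to a vertex $y'\in R$, such that only its first two vertices touch $L$ and only its last two vertices touch $R$. It is \emph{alive} in $U'\subseteq U$ if $y$ lies in the component of $s$ in $(U'\cap L)\cup\{s\}$, and $y'$ lies in the component of $s'$ in $(U'\cap R)\cup\{s'\}$. Otherwise it is \emph{dead}.

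A probability distribution $\pi$ on polynomially many bridges is \emph{$\eps$-diffuse} if a random bridge touches any fixed vertex of $U$ with probability at most $\eps$, and touches any fixed bridge from the support of $\pi$ with probability at most $\eps$.

\begin{lemma}\label{lem:bridges}
There is $\eps\in(0,1)$, with $1/\eps$ polylogarithmic, such that the following holds in this setting. If $\pi$ is $\eps$-diffuse, then $U$ can be reduced to subsets in each of which a $\pi$-random bridge is dead with probability at least $\eps$.
\end{lemma}
\begin{proof}
By Ramsey's theorem there is a constant $k$ such that every coloring of the triples of a $k$-element set with two colors has a monochromatic subset of size $35$. Put
\[
\delta=\frac1{10k^2},\quad d'=1+\frac{2d}{\delta^2},\quad p=\frac1{10d'},\quad
\theta_1=\delta\Bigl(\frac{p\delta}4\Bigr)^2,\quad m_*=\frac{p\theta_1}4\cdot\frac{p\delta}4,\quad
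\eps=\frac{m_*p\theta_1^2}4.
\]

A \emph{refinement of density $m$} of a distribution is obtained by attaching extra random data to its samples and conditioning on an event of probability at least $m$. Densities multiply under repeated refinement. A refinement of density $m$ increases the probability of an event concerning one sample by a factor of at most $1/m$, and that of an event concerning two independent samples by a factor of at most $1/m^2$.

A \emph{left marking} of a refinement of $\pi$ assigns to each sample a connected set $C\subseteq L$, its \emph{mark}, that contains the first vertex $y$ of the bridge. The \emph{overlap} of the marking is the probability that the marks of two independent samples touch. A marking is
\begin{itemize}
\itemsep0em
\item \emph{massive} if $\pi(y\in C)\geq\eps$ for every mark $C$;
\item \emph{anchored} if some vertex of $U$, the \emph{anchor}, has a neighbor in every mark.
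\end{itemize}
Right markings are defined symmetrically.

\begin{claim}\label{clm:marking}
Let $\pi'$ be a refinement of $\pi$ of density $m_*$, and let $\theta\in\{\theta_1,\delta\}$. In quasipolynomial time we can find either a reduction as required by the lemma, or one of the following:
\begin{enumerate}[(a)]
\itemsep0em
\item an event of $\pi'$-probability at least $3/4$ and, for $\pi'$ conditioned on it, a massive left marking with overlap at most $2\delta$;
\item a refinement of $\pi'$ of density $p\theta/4$ with an anchored left marking of overlap at most $\theta$.
\end{enumerate}
The same holds for right markings.
\end{claim}
\begin{claimproof}
We build a reduction, and show that each outcome either is as required by the lemma or yields (a) or (b). Note that an event of $\pi$-probability at most $\eps$ has $\pi'$-probability at most $p\theta^2/4$.

Start with $U'=U$ and $S=\{s\}$. While $(U'\cap L)\setminus N[S]$ has a component $C$ with $\pi'(y\in C)>\delta$, apply Theorem~\ref{thm:splitter} to $U'$, with $\mu$ the distribution of $y$ conditioned on $y\in C$. Replace $U'$ by the outcome and add its $\mu$-splitter to $S$. Each time, the sum of $\pi'(y\in C)^2$ over all components $C$ drops by at least $\delta^2/2$. So the process stops after at most $2/\delta^2$ iterations, with $|S|\leq d'$.

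If $y$ lies in a component $C$ of $(U'\cap L)\setminus N[S]$, call the sample \emph{large} if $\pi(y\in C)\geq\eps$, and \emph{small} otherwise. If large samples have $\pi'$-probability at least $3/4$, then marking them with their components gives (a). So assume they do not. By diffuseness, $\pi'(y\in N[S])\leq d'p\theta^2/4\leq1/20$. Hence, with probability at least $1/5$, the sample is small or $y\notin U'\cup N[S]$. In the latter case the bridge is dead in $U'$.

To a small sample with component $C$ assign the bucket of all singletons $\{z\}$ with $z\in N_{U'\cap L}(C)$. Give the other samples empty buckets. Each such $z$ lies in $N[S]\setminus S$, so it has a neighbor in $S$. Apply Lemma~\ref{lem:branching} to $U'$ with threshold $p\theta/8$, and consider an outcome $U''$.

If the bucket of a small sample has no member in $U''$, then its bridge is dead in $U''$, because $C$ does not touch $s$. If a bridge is dead with $\pi'$-probability at least $1/10$, then it is dead with $\pi$-probability at least $m_*/10\geq\eps$, as required. So we may assume that with probability at least $1/10$ the bucket has a member in $U''$. Attach a uniformly random such member $z$ to the sample. There is $q\in S$ such that, with probability at least $p$, the vertex $z$ is defined and adjacent to $q$. Condition on this event.

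For two independent samples with data $(C,z)$ and $(C',z')$, we now have
\[
\Pr[C=C']\leq\theta^2/4\qquad\text{and}\qquad\Pr\bigl[z'\in N[z]\bigr]\leq\theta/8,
\]
where the second bound holds because $U''$ has no heavy vertex. Suppose every possible value of $z$ has a neighbor in $C'$ with probability at most $\theta/4$. Then the marks $C\cup\{z\}$ are anchored at $q$ and have overlap at most $\theta^2/4+\theta/8+\theta/2\leq\theta$. Otherwise some vertex $z_0$ has a neighbor in $C$ with probability greater than $\theta/4$. Conditioned on this, the marks $C$ are anchored at $z_0$ and have overlap at most $(\theta^2/4)/(\theta/4)=\theta$. Both cases give (b).
\end{claimproof}

We may assume that Claim~\ref{clm:marking} never returns the required reduction. Apply it to $\pi$, with $\theta=\theta_1$, once on each side. If both applications give (a), condition on both events. Their intersection has probability at least $1/2$, and conditional probability at least $2/3$ within each event. So both overlaps are at most $5\delta$.

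Otherwise, by symmetry, we have a refinement $\pi_1$ of density $p\theta_1/4$ with an anchored left marking of overlap at most $\theta_1$. Apply the claim to $\pi_1$ on the right side, with $\theta=\delta$. We get a refinement of $\pi_1$ of density $p\delta/4$ whose right overlap is at most $2\delta$. Its left overlap is at most $\theta_1/(p\delta/4)^2=\delta$.

In either case we have a refinement of $\pi$ of density $m_*$ with a left and a right marking, each massive or anchored and each of overlap at most $5\delta$. Since $\eps/m_*\leq\delta$ and $\binom k2\cdot11\delta+2k\delta<1$, there are $k$ samples such that:
\begin{itemize}
\itemsep0em
\item their bridges $P_1,\ldots,P_k$ are pairwise anticomplete, and anticomplete to the anchors;
\item their left marks $C_1,\ldots,C_k$ are pairwise anticomplete, and so are their right marks.
\end{itemize}
We can find such samples by exhaustive search.

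Let $F$ consist of $L$, the left anchor if there is one, and the interiors of $P_1,\ldots,P_k$. The \emph{terminal} of $P_j$ in $F$ is its penultimate vertex, which has degree one in $F$. Define $F'$ symmetrically using $R$, with the second vertices of the bridges as terminals.

\begin{claim}\label{clm:theta}
There are no three bridges whose terminals lie in an induced tree both in $F$ and in $F'$.
\end{claim}
\begin{claimproof}
Suppose there are, and take minimal such trees. Each is a subdivided claw whose leaves are the three terminals. Consider the tree in $F$. Among the interior vertices of a bridge, only the first has neighbors in $F$ outside this interior. So the tree consists of the interiors of the three bridges and a subset of $N_U[L]$, and its center lies in $N_U[L]$. The same holds for the other tree and $N_U[R]$.

The sets $N_U[L]$ and $N_U[R]$ are anticomplete, since $\dist_U(L,R)\geq4$. Hence the union of the two trees is an induced theta. Each of its paths contains the interior of a bridge, and so has length at least $t$, a contradiction.
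\end{claimproof}

By the choice of $k$ and by symmetry, we may assume that the terminals of $P_1,\ldots,P_{35}$ are constricted in $F$. Theorem~\ref{thm:tree} gives a decomposition of $F$ with these $35$ terminals. Let $v$ be the left anchor if the left marking is anchored, and let $v=s$ otherwise. Starting with $F$, isolate a piece containing $v$ by selection. Let $F''$ be any possible result.

Let $P_j^-$ be $P_j$ without its last vertex. This is a connected subset of $F$ that contains a terminal and meets $C_j$. Only vertices from four potatoes were deleted, so by Lemma~\ref{lem:terminals}(i) and (iii), at most $4\cdot(1+6)=28$ of the sets $C_j\cup P_j^-$ with $j\leq35$ lost a vertex. The three pieces from Lemma~\ref{lem:isolation} contain at most six terminals. So for some $j\leq35$, the set $C_j\cup P_j^-$ is contained in a component of $F''$ that is disjoint from $N[v]$.

This is impossible for an anchored marking. Thus the left marking is massive and $v=s$. Every bridge whose first vertex lies in $C_j$ is dead in $U\setminus(F\setminus F'')$, and these bridges have $\pi$-probability at least $\eps$. The sets $U\setminus(F\setminus F'')$, over all possible results $F''$, are the children of a covering step. This is the required reduction.
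\end{proof}

\subsection{Moving a separator into few balls}

\begin{lemma}\label{lem:balls}
There are polylogarithmic $g$ and $\rho$ with the following property. Suppose $\Omega\subseteq U$ separates $s$ from $s'$ in $U$, and $\dist_U(\{s,s'\},\Omega)>\rho$. Then $U$ can be reduced to subsets $U'$ containing $s$ and $s'$, each given with a set $\Gamma\subseteq\Omega\cap U'$ such that $|\Gamma|\leq g$ and $N^\rho_{U'}[\Gamma]$ separates $s$ from $s'$ in $U'$.
\end{lemma}
\begin{proof}
Take $\eps$ from Lemma~\ref{lem:bridges}, and put $r^*=(t+1)(\lfloor\log_{4/3}n\rfloor+1)$ and $\rho=4r^*$. We keep writing $U$ for the current set, which always contains $s$ and $s'$. We maintain an integer $r\leq r^*$ and sets $\Sigma,\Gamma\subseteq\Omega\cap U$ such that
\[
M=N_U^r[\Sigma]\cup N_U^{r+3r^*}[\Gamma]
\]
separates $s$ from $s'$ in $U$. Note that $s,s'\notin M$. Initially $r=0$, $\Sigma=\Omega$ and $\Gamma=\emptyset$. We repeat the following round.

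\smallskip\noindent\textbf{1. Merging.}
While some $\gamma\in\Sigma$ has more than $\eps|\Sigma|/2$ members of $\Sigma$ within distance $3r^*$, counting $\gamma$ itself, remove these members from $\Sigma$ and add $\gamma$ to $\Gamma$. This can only enlarge $M$. If $\Sigma$ is now empty, stop.

\smallskip\noindent\textbf{2. Growing.}
Increase $r$ by $t+1$. Let $L$ and $R$ be the components of $U\setminus M$ containing $s$ and $s'$. Every path from $L$ to $R$ meets the previous set $M$, which is at distance at least $t+2$ from $L$. So $\dist_U(L,R)\geq t+2$. For $\gamma\in\Sigma$, let $L_\gamma$ and $R_\gamma$ be the sets of vertices of $L$ and $R$, respectively, at distance exactly $r+1$ from $\gamma$.

For each $(y,y')\in L_\gamma\times R_\gamma$, take shortest paths from $y$ and $y'$ to $\gamma$, and choose an induced path from $y$ to $y'$ in their union. Apart from $y$, $y'$ and their successors, all vertices of the two shortest paths are at distance less than $r$ from $\gamma$, so they have no neighbors in $U\setminus M$. Hence the chosen path is a bridge, and it is contained in $N_U^{r+1}[\gamma]$. We call $\gamma$ its \emph{center}.

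\smallskip\noindent\textbf{3. Destroying bridges.}
Suppose $L_\gamma\times R_\gamma\neq\emptyset$ for at least half of the vertices $\gamma\in\Sigma$. Let $\pi$ choose such a $\gamma$ uniformly, and then the bridge of a uniformly random pair from $L_\gamma\times R_\gamma$. The bridges that touch a fixed vertex, or a fixed bridge of the support, have their centers within distance $2r+4\leq3r^*$ of one member of $\Sigma$. There are at most $\eps|\Sigma|/2$ such centers, and each is chosen with probability at most $2/|\Sigma|$. So $\pi$ is $\eps$-diffuse.

Apply Lemma~\ref{lem:bridges}, put $M\cup\{s,s'\}$ back into the outcome, and call the result $U$. The balls defining $M$ are unchanged and no distance has decreased. Recompute $L$, $R$, $L_\gamma$ and $R_\gamma$. These sets can only shrink, and the pair of each dead bridge disappears. As in Lemma~\ref{lem:branching}, the sum
\[
\sum_{\gamma\in\Sigma}\ln\bigl(1+|L_\gamma|\,|R_\gamma|\bigr),
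\]
which is $\Oh(|\Sigma|\log n)$, drops by at least $\eps|\Sigma|/4$. So after $\Oh(\eps^{-1}\log n)$ repetitions, $L_\gamma\times R_\gamma$ is empty for more than half of the vertices $\gamma\in\Sigma$.

\smallskip\noindent\textbf{4. Dropping centers.}
By symmetry, assume $L_\gamma=\emptyset$ for at least a quarter of the vertices $\gamma\in\Sigma$, and remove these from $\Sigma$. To see that the smaller set $M$ still separates $s$ from $s'$, consider a path from $s$ to $s'$ and its first vertex $x$ in the old set $M$. The predecessor of $x$ lies in $L$. If $x\in N^r_U[\gamma]$ for a member $\gamma$ of the old set $\Sigma$, then this predecessor lies in $L_\gamma$, so $\gamma$ was kept. Hence $x$ remains in $M$.

\smallskip
Every completed round multiplies $|\Sigma|$ by at most $3/4$. So there are at most $\lfloor\log_{4/3}n\rfloor+1$ of them, and indeed $r\leq r^*$ throughout. Every merge multiplies $|\Sigma|$ by at most $1-\eps/2$, so $|\Gamma|\leq g:=1+2\eps^{-1}\ln n$. At the end $\Sigma=\emptyset$ and $M\subseteq N^\rho_U[\Gamma]$.
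\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Take $g$ and $\rho$ from Lemma~\ref{lem:balls}. Put $m=\lfloor\log_2n\rfloor+1$ and $\lambda=4m\rho+2$. Let $\Omega_0$ be the set of vertices at distance exactly $2m\rho+1$ from $s$ in $U$. It separates $s$ from $s'$ and is at distance greater than $2m\rho$ from both. Put $W_0=U$.

For $j=1,\ldots,m$ we proceed as follows. We have a current set containing $s$ and $s'$, in which they are separated by a set $\Omega_{j-1}\subseteq N_U^{(j-1)\rho}[\Omega_0]$. In particular, $\Omega_{j-1}$ is at distance greater than $m\rho$ from $s$ and $s'$.

Apply Lemma~\ref{lem:spreading} to the current set, with $W=W_{j-1}$, radius $m\rho$ and $\delta=1/(2g)$. Put $s$ and $s'$ back, and call the result $U_j$. This does not change the balls of radius $m\rho$ around vertices of $\Omega_{j-1}$. Now apply Lemma~\ref{lem:balls} to $U_j$ and $\Omega_{j-1}\cap U_j$. The outcome $U_j'$ is the new current set, and comes with a set $\Gamma_j\subseteq\Omega_{j-1}$ of size at most $g$. Define
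\[
\Omega_j=N^\rho_{U_j'}[\Gamma_j]\qquad\text{and}\qquad W_j=W_{j-1}\cap N_{U_j}^{m\rho}[\Gamma_j].
\]
Then $|W_j|\leq|W_{j-1}|/2$, so $W_m=\emptyset$.

The current sets are nested, and $\Gamma_{i+1}\subseteq\Omega_i$ for every $i<m$. Therefore $\Omega_m\subseteq N_{U_j}^{(m-j+1)\rho}[\Gamma_j]$ for every $j$, and so $\Omega_m\subseteq W_m=\emptyset$. Thus the empty set separates $s$ from $s'$ in $U_m'$.
\end{proof}

\section{Proofs of main theorems}\label{sec:main}

\subsection{Combinatorial result}

\begin{proof}[Proof of Theorem~\ref{thm:combinatorial}]
We may assume $U\neq\emptyset$. Let $\mu$ be uniform on $U$, take $\lambda$ from Theorem~\ref{thm:cut}, and put $m=\lfloor\log_2n\rfloor+1$ and $U_0=W_0=U$.

For $j=1,\ldots,m$, apply Lemma~\ref{lem:spreading} to $U_{j-1}$, with $W=W_{j-1}$, radius $\lambda+1$ and $\delta=1/(2d)$. Then apply Theorem~\ref{thm:splitter} to the outcome. We obtain $U_j\subseteq U_{j-1}$ with a $\mu$-splitter $S_j\subseteq U_j$. Put
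\[
W_j=W_{j-1}\cap N_{U_j}^{\lambda+1}[S_j].
\]
Deleting vertices only shrinks balls, so $|W_j|\leq|W_{j-1}|/2$. Hence $W_m=\emptyset$.

Next, start with $X=U_m$ and process all triples $(j,s,s')$ with $s\in S_j$, $s'\in S_m$ and $\dist_{U_j}(s,s')>\lambda$. There are at most $md^2$ of them. For each, $X\cup\{s,s'\}$ is a subset of $U_j$, so Theorem~\ref{thm:cut} applies to it. Intersect the resulting reduction with $X$, and let the outcome be the new set $X$. From then on, no connected subset of $X$ touches both $s$ and $s'$.

Finally, split $X$ into components. Suppose some component $C$ has more than $|U|/2$ vertices. For every $j$ we have $C\subseteq U_j$, and $S_j$ is a $\mu$-splitter of $U_j$, so $C$ touches some $s_j\in S_j$. Choose $v\in C\cap N[s_m]$. Since $C$ touches both $s_j$ and $s_m$, the triple $(j,s_j,s_m)$ was not processed. Thus $\dist_{U_j}(s_j,s_m)\leq\lambda$, and $v\in N_{U_j}^{\lambda+1}[S_j]$. This holds for every $j$, so $v\in W_m=\emptyset$, a contradiction.
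\end{proof}

\subsection{Solving Maximum Weight Independent Set}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
Starting with $V(G)$, compose $\lfloor\log_2n\rfloor+1$ applications of Theorem~\ref{thm:combinatorial}. In quasipolynomial time we obtain a reduction of polylogarithmic depth $h$ all of whose outcomes are empty.

Now solve MWIS recursively along this reduction, using Lemma~\ref{lem:step}. A call on a subset of a node takes polynomial time and makes $n^{\Oh(1)}$ calls on subsets of its children. Calls at the leaves are trivial. The total time is $n^{\Oh(h)}$.

In all the polylogarithmic and quasipolynomial bounds above, the exponent of $\log n$ is independent of $t$. This gives the absolute constant $C$.
\end{proof}

\section{Conclusion and open problems}

We have shown that forbidding long induced thetas is enough to solve MWIS in quasipolynomial time. The method does not give polynomial time, and the exponent $C$ that it produces is large. It would be interesting to determine the right exponent.

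A broader problem is to classify the graphs $H$ for which MWIS is solvable in quasipolynomial time in graphs with no induced subdivision of $H$. All thetas lie on the positive side by Theorem~\ref{thm:algorithm}, and large walls lie on the negative side by~\cite{BC}. A natural next case is a disjoint union of long thetas, for which the induced minor version was studied in~\cite{CMPRR}.

Our proof uses the absence of long thetas in only two places: to show that the leaves of a long claw are constricted, and in Claim~\ref{clm:theta}. The argument of Section~\ref{sec:main} needs only the conclusions of Theorems~\ref{thm:splitter} and~\ref{thm:cut}, so it applies to any class for which these two can be established.

\end{document}
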